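# Quasi-isometries of cusped spaces come from the groups: a sharp converse to Groff's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Groff proved that a quasi-isometry between relatively hyperbolic groups extends to their cusped spaces, provided that the peripheral subgroups are not themselves relatively hyperbolic. We prove the converse, with no hypothesis on the peripheral subgroups. Every quasi-isometry between cusped spaces is induced by a quasi-isometry of the groups preserving the peripheral structures, unless the spaces are quasi-isometric to a rank one symmetric space. The same holds for cusp-uniform actions with cusps of arbitrary shape. The main new tool is that a proper, unbounded, isometrically homogeneous space with a nondegenerate continuum and a quasi-Möbius inversion is quasisymmetric to a Carnot group.

## 1. Introduction

A *pair* $(G,\mathcal P)$ is a finitely generated group $G$, hyperbolic relative to a finite, possibly empty, family $\mathcal P$ of infinite subgroups. We assume that the Bowditch boundary $\partial(G,\mathcal P)$ has more than two points. We write $X(G,\mathcal P)$ for the Groves–Manning cusped space and give its boundary a visual metric. A *quasi-isometry of pairs* is a quasi-isometry of the groups that matches the left cosets of peripheral subgroups bijectively, up to uniformly bounded Hausdorff distance.

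"Symmetric space" always means a rank one symmetric space of noncompact type. A pair is a *lattice pair* for a symmetric space $S$ if, modulo a finite normal subgroup, it is a lattice in $\operatorname{Isom}(S)$ with its cusp subgroups.

### Previous results

* Groff [Gr, Theorem 6.3] assumed that no member of $\mathcal P$ is properly relatively hyperbolic. He proved that every finitely generated group $G'$ quasi-isometric to $G$ has a peripheral structure $\mathcal P'$ with $X(G',\mathcal P')$ quasi-isometric to $X(G,\mathcal P)$. Under his hypothesis, quasi-isometries are quasi-isometries of pairs, by Behrstock–Druţu–Mosher [BDM].
* Healy–Hruska [HH, Theorem 1.2] and Mackay–Sisto [MS] showed that every quasi-isometry of pairs extends to the cusped spaces and induces a quasisymmetry of the boundaries.
* Converses are known for boundary maps that are *assumed* to preserve parabolic points and to satisfy further conditions at them. Examples are the shadow-respecting maps of [MS] and the relative quasi-Möbius maps of Pal–Sardar [PS].
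* The converse fails for lattices. The space $X(G,\mathcal P)$ is quasi-isometric to $S$ if and only if $(G,\mathcal P)$ is a lattice pair for $S$ [HH, Theorem 1.3]. However, incommensurable non-uniform lattices in $\operatorname{Isom}(\mathbb H^3)$ are not quasi-isometric [Sc].
* Groves–Stark–Walsh–Whyte [GSWW] proved in 2026 that if a space with a standard horoball over an infinite finitely generated group is quasi-isometric to a finitely generated group, then it is quasi-isometric to a symmetric space. This settles the comparison of two cusped spaces when one of them has no cusps.

### New results

A *model* of $(G,\mathcal P)$ is a proper geodesic hyperbolic space $X$ with a cusp-uniform action of $(G,\mathcal P)$, such that every point is uniformly close to a bi-infinite geodesic. *Cusp-uniform* means the following. The action is proper and isometric, and $\mathcal P$ represents the conjugacy classes of maximal parabolic subgroups. Moreover, $G$ acts cocompactly on the complement $X_0$ of an invariant family of disjoint open horoballs $B_p$ centred at the parabolic points. We fix a base point $o\in X_0$.

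The cusped space is a model. So is the convex hull of the limit set of a non-elementary geometrically finite group acting on a Hadamard manifold of pinched negative curvature [Bo1].

**Theorem A.** *Let $X,X'$ be models of $(G,\mathcal P),(G',\mathcal P')$, and suppose that $X$ is not quasi-isometric to a symmetric space. Then for every quasi-isometry $f:X\to X'$ there is a quasi-isometry of pairs $q:(G,\mathcal P)\to(G',\mathcal P')$ with*
$$\sup_{g\in G}d\big(f(go),q(g)o'\big)<\infty .$$
*This bound and the constants of $q$ depend only on the two pointed models, the word metrics, and the constants of $f$. The boundary map $\partial f$ takes the set of parabolic points onto the set of parabolic points.*

This turns Groff's theorem into an equivalence and identifies all the exceptions. Write $\mathrm{QI}$ for the group of self-quasi-isometries modulo bounded distance, and $\mathrm{QS}$ for the group of quasisymmetric self-homeomorphisms.

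**Theorem B.**

1. *Two pairs have quasi-isometric cusped spaces, or equivalently quasisymmetric Bowditch boundaries, if and only if they are quasi-isometric as pairs or are lattice pairs for the same symmetric space.*
2. *The extension map $\mathrm{QI}(G,\mathcal P)\to \mathrm{QI}(X(G,\mathcal P))\cong\mathrm{QS}(\partial(G,\mathcal P))$ is an isomorphism if and only if $(G,\mathcal P)$ is not a non-uniform lattice pair.*
3. *Suppose that $(G,\mathcal P)$ satisfies Groff's hypothesis and is not a lattice pair. A finitely generated group is quasi-isometric to $G$ if and only if it has a peripheral structure whose cusped space is quasi-isometric to $X(G,\mathcal P)$. Moreover, $\mathrm{QI}(G)\cong\mathrm{QS}(\partial(G,\mathcal P))$.*

Thus, outside the lattice case, a quasisymmetry between Bowditch boundaries needs no conditions at the parabolic points in order to come from the groups.

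**Corollary C.**

1. *If a model of a pair with $\mathcal P\neq\emptyset$ is quasi-isometric to a finitely generated group, then it is quasi-isometric to a symmetric space.*
2. *If two complete finite-volume manifolds of pinched negative curvature have quasi-isometric universal covers, then either their fundamental groups are quasi-isometric or the covers are quasi-isometric to a symmetric space.*
3. *Consider two non-elementary geometrically finite groups in pinched negative curvature whose limit sets are not homeomorphic to spheres. Every quasisymmetry between the limit sets preserves parabolic points and is induced by a quasi-isometry of the groups.*

Part 1 extends the cusped-space case of [GSWW] to cusps of arbitrary shape.

As in [GSWW], we take a limit deep inside a cusp. Their argument identifies the limit using the standard shape of the horoball, and then applies a theorem about cobounded quasi-actions. Neither step is available here. The first is replaced by the following result.

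**Theorem D.** *Let $M$ be a proper unbounded metric space that has a transitive isometry group and contains a continuum with more than one point. Suppose that some quasi-Möbius homeomorphism of $M\cup\{\infty\}$ moves $\infty$. Then $M$ is quasisymmetric to a Carnot group.*

Related results are due to Freeman–Le Donne [FL], for Möbius and strongly quasi-Möbius inversions, and to Carrasco Piaggio [CP], for boundaries of Heintze groups. Theorem D assumes no Lie structure and no dilations. The second step is replaced by Tukia's argument at a conical point [Tu].

## 2. Background

Balls $B(x,r)$ are closed. The symbols $\lesssim$ and $\asymp$ denote inequality and equality up to uniform multiplicative constants.

### Quasi-Möbius maps

Let $\eta$ be a self-homeomorphism of $[0,\infty)$. A homeomorphism $h$ is *$\eta$-quasisymmetric* if $d(ha,hb)/d(ha,hc)\le\eta\big(d(a,b)/d(a,c)\big)$. It is *$\eta$-quasi-Möbius* if $[ha,hb,hc,hw]\le\eta([a,b,c,w])$ for distinct points, where
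$$[a,b,c,w]=\frac{d(a,b)\,d(c,w)}{d(a,c)\,d(b,w)}.$$

For proper unbounded $M$, cross-ratios on $\hat M=M\cup\{\infty\}$ are defined by deleting the factors containing $\infty$. They are comparable to the cross-ratios of a metric on the compact space $\hat M$. The *pole* of a homeomorphism $h$ of $\hat M$ is $h^{-1}(\infty)$.

We use the following standard facts [Vä, BK, He].

* Both classes of maps are quantitatively closed under composition and inversion.
* Quasisymmetric maps are quasi-Möbius. Quasi-Möbius maps between compact spaces are quasisymmetric. An $\eta$-quasi-Möbius map fixing $\infty$ is $\eta$-quasisymmetric.
* Suppose that uniformly quasi-Möbius homeomorphisms of a compact metric space take uniformly separated triples to uniformly separated triples. Then a subsequence converges uniformly, together with the inverses, to a quasi-Möbius homeomorphism.
* Uniformly quasisymmetric homeomorphisms normalized at two points are uniformly bounded and equicontinuous on bounded sets, as are their inverses. Hence they subconverge to a quasisymmetric homeomorphism between pointed Gromov–Hausdorff limits.

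### Models

Peripheral subgroups of a pair are finitely generated [Os]. We use the following facts about a model $X$; see [Bo2, §6], [HH] and [BS, Chapters 5 and 7].

**(X1)** The group $G$ acts on $\partial X$ by uniformly quasi-Möbius maps, with no global fixed point and with limit set $\partial X$. There are countably many parabolic points. Every other point $z$ is *conical*: there are $g_n\in G$ and $a\ne b$ such that $g_nz\to a$ and $g_n\to b$ locally uniformly on $\partial X\setminus\{z\}$.

**(X2)** Let $p$ be a parabolic point with stabilizer $P$, and let $\gamma$ be a ray from $o$ to $p$. Then $P$ acts cocompactly on $\partial X\setminus\{p\}$, the Busemann function of $\gamma$ is bounded on $Po$, and $d(\gamma(t),Go)\to\infty$. The horoball $B_p$ lies in a bounded neighbourhood of $P\gamma$, and $p$ is its only accumulation point in $\partial X$. Its frontier is at finite Hausdorff distance from $Po$.

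**(X3)** The space $X$ is visual and $\partial X$ is uniformly perfect. Quasisymmetries between boundaries of such spaces correspond bijectively to quasi-isometries modulo bounded distance. Uniform quasi-isometries induce uniformly quasi-Möbius maps, and they preserve Gromov products up to uniform multiplicative and additive errors.

### Carnot groups

A Carnot group $N$ has a first layer $V_1$, dilations $\delta_t$ and a homogeneous dimension $Q$. Each inner product on $V_1$ defines a Carnot–Carathéodory metric, and all these metrics are bi-Lipschitz equivalent. Let $\pi:N\to N/[N,N]=V_1$ be the projection.

We call $N$ *Iwasawa* if it is the nilpotent Iwasawa factor of a simple Lie group of real rank one. In that case $\hat N$ is quasi-Möbius equivalent to the boundary of the corresponding symmetric space [Pa].

**(N1)** (Gleason–Montgomery–Zippin, Berestovskii, Mitchell; see [LD, Theorems 2.1–2.3].) Let $(Y,\rho)$ be a proper geodesic space of finite topological dimension with a transitive isometry group. As $t\to\infty$, the pointed spaces $(Y,t\rho,y)$ converge to a sub-Finsler Carnot group. Its metric is bi-Lipschitz to a Carnot–Carathéodory metric.

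**(N2)** ([Pa], [HKST]; see also [DFX, §§2–3].) Suppose $Q>1$, and let $h$ be a locally $\eta$-quasisymmetric homeomorphism between domains of $N$. The Pansu differential $Dh$ exists and is a graded automorphism almost everywhere. Both $h$ and $h^{-1}$ preserve null sets, and the change of variables formula holds with Jacobian $J_h=|\det Dh|$. For $\xi\in V_1^*$, the function $\xi\circ\pi\circ h$ lies in the horizontal Sobolev space $W^{1,Q}_{\rm loc}$, with horizontal differential $\xi\circ Dh|_{V_1}$.

**(N3)** (Capogna–Cowling [CC]; Cowling–Ottazzi [CO, Theorem 4.1].) Suppose in addition that $\dim N\geq3$ and that $Dh|_{V_1}$ is almost everywhere a similarity of a fixed inner product. Then $h$ is smooth and conformal. If $N$ is not Iwasawa, $h$ is the restriction of an automorphism of $N$ followed by a translation.

## 3. Proof of Theorem D

Fix $e\in M$ and put $|x|=d(e,x)$. The group $H=\operatorname{Isom}(M)$ is locally compact and second countable. It acts properly, and its orbit maps are open. Let $\mathrm{QM}$ be the group of quasi-Möbius homeomorphisms of $\hat M$.

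We will show that the number of small steps needed to join two points depends, up to a constant factor, only on their distance and the step size. Rescaling these numbers gives a geodesic metric, to which (N1) applies.

### 3.1. Connectedness and changes of scale

The stabilizer of $\infty$ in $\mathrm{QM}$ is transitive on $M$, and some element moves $\infty$. So $\mathrm{QM}$ is 2-transitive. Fix $\iota\in\mathrm{QM}$ interchanging $e$ and $\infty$.

**Lemma 3.1.** *The space $M$ is connected, the identity component $H^\circ$ acts transitively, and every compact subset of $M$ lies in a continuum in $M$.*

*Proof.* By 2-transitivity, any two points of $\hat M$ lie in a continuum. So $\hat M$ is a continuum and has a non-cut point. By transitivity, $\infty$ is a non-cut point, so $M$ is connected.

Let $H_e$ be the compact stabilizer of $e$. The space $H/H^\circ H_e$ is totally disconnected and is a continuous image of $M$. It is therefore a point, and $H^\circ$ is transitive.

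A connected locally compact group is homeomorphic to the product of a compact connected group and a Euclidean space [MZ, §4.13]. So every compact subset of $H^\circ$ lies in a continuum. By properness, the same holds in $M$. ∎

In particular, $|x|$ takes every positive value.

**Lemma 3.2.** *There are uniformly quasisymmetric homeomorphisms $D_x:M\to M$, for $x\neq e$, with $D_xe=e$ and $|D_xx|\asymp1$.*

*Proof.* For a triple $\tau$ of distinct points of $\hat M$, let $\sigma(\tau)\in(0,\infty)$ be the least of its three distances. This is a continuous function of $\tau$. Put $\tau=(\infty,e,x)$.

Suppose that $x$ is so close to $e$ that $|\iota x|>1$. The function $g\mapsto\sigma(\iota g\tau)$ on $H^\circ$ equals $|\iota x|$ at the identity. It tends to $0$ as $ge\to\infty$, since all three points then tend to $e$. By connectedness it takes the value $1$. If $|x|$ is large, first apply $\iota$ to $\tau$ and then argue in the same way. The remaining $x$ lie in a compact subset of $M\setminus\{e\}$, and for them we take $D_x=\mathrm{id}$.

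In the first two cases, a further isometry moves the triple into the set $T$ of triples that have $\sigma=1$ and contain both $e$ and a point at distance $1$ from $e$. This is a compact set of triples of distinct points.

Choose $R$ such that for each $a\in\hat M$, either $a$ or $\iota a$ lies in $B(e,R)$. The family
$$\mathcal F=\{\iota g,\ \iota g\iota:\ g\in H,\ |ge|\le R\}$$
is compact, and every point of $\hat M$ is sent to $\infty$ by some member. Use it to send the first point of our triple to $\infty$. Since $\mathcal FT$ is compact, the other two points are now at distance $\asymp 1$. An isometry moves the second point to $e$.

The resulting map $D_x$ is a product of boundedly many isometries and copies of $\iota$, and it fixes $\infty$. So it is uniformly quasisymmetric. ∎

By the normalization in Lemma 3.2 we have:

**(Z)** The maps $D_x:(M,d/|x|)\to(M,d)$ and their inverses are uniformly bounded and equicontinuous on balls of any fixed radius about $e$.

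Thus $D_x$ takes $|x|/2$-separated subsets of $B(e,|x|)$ to uniformly separated subsets of a fixed compact ball. Hence $M$ is doubling. Also, pulling back by $D_x$ a fixed continuum containing that ball shows that any two points $y,z$ lie in a continuum of diameter $\lesssim d(y,z)$.

### 3.2. Measure and chains

Let $\nu$ be a left Haar measure on $H$, and let $m$ be its image under $g\mapsto ge$. The measure $m$ is $H$-invariant. Put $V(r)=m(B(e,r))$. Then
$$V(2r)\lesssim V(r),\qquad V(4r)\ge2V(r).\tag{1}$$
The first inequality follows from doubling. For the second, use the disjoint $r$-balls about $e$ and about a point at distance $3r$ from $e$.

The group $H$ is unimodular. Indeed, let $A_R=\{g:|ge|\le R\}$. If $g\in A_R$, then $A_Rg\subset A_{2R}$. By (1), the modular homomorphism is bounded, hence trivial. Consequently
$$\nu\{g:gz\in E\}=m(E)\quad\text{for every }z\in M\text{ and every Borel set }E.\tag{2}$$

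An *$r$-chain* is a finite sequence of points with consecutive distances at most $r$. Let $\ell_r(x,y)$ be the least number of steps in an $r$-chain from $x$ to $y$. This is an $H$-invariant metric, and
$$\ell_r(x,y)\lesssim 1+\frac{V(d(x,y))}{V(r)}.\tag{3}$$
To see this when $d(x,y)>r$, join $x$ to $y$ by a continuum of diameter $\lesssim d(x,y)$ and take a shortest $r$-chain from $x$ to $y$ within it. The $r/2$-balls about its even-numbered points are disjoint, so (1) gives (3).

The next lemma is a discrete form of the classical length–area argument.

**Lemma 3.3.** *Let $h\in\mathrm{QM}$ be $\eta$-quasi-Möbius with pole $w$. Let $E\subset M$ be compact with $d(E,w)\ge2r$, and let $E^r$ be its closed $r$-neighbourhood. Let $x_0,\dots,x_n$ be an $r$-chain. Let $U\subset H$ be a Borel set of positive measure such that $gx_i\in E$ for all $g\in U$ and all $i$. Then for each $t>0$, some $g\in U$ satisfies*
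$$\ell_t(hgx_0,hgx_n)\le Cn\left(1+\frac{V(r)\,m(hE^r)}{V(t)\,\nu(U)}\right),$$
*where $C$ depends only on $\eta$ and $M$.*

*Proof.* Let $x,y\in E$ with $0<d(x,y)\le r$, and let $z\in\hat M\setminus B(x,r)$ with $z\ne w$. Then $[x,y,z,w]\le2$. This is immediate if $z$ or $w$ is $\infty$, and otherwise follows from $d(z,w)\le2d(x,z)+d(y,w)$.

Hence $d(hx,hy)\le\eta(2)\,d(hx,hz)$. So $hB(x,r)$ contains a ball about $hx$ of radius comparable to $d(hx,hy)$, and
$$V(d(hx,hy))\lesssim m(hB(x,r)).$$
By (2) and Fubini's theorem, for each $i$,
$$\int_U m\big(hB(gx_i,r)\big)\,d\nu(g)\le\int_E m\big(hB(z,r)\big)\,dm(z)\le V(r)\,m(hE^r).$$
Therefore some $g\in U$ satisfies
$$\sum_{i=1}^n V\big(d(hgx_{i-1},hgx_i)\big)\lesssim \frac{n\,V(r)\,m(hE^r)}{\nu(U)}.$$
Apply (3) to each consecutive pair and add. ∎

### 3.3. Joining arbitrary points by short chains

For $j\in\mathbb Z$, put $r_j=\min\{r:V(r)\ge2^{-j}\}$. By (1),
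$$V(r_j)\asymp2^{-j},\qquad r_{j+1}\le r_j\le4r_{j+1},\qquad \lim_{s\to\infty}\ \sup_j\frac{r_{j+s}}{r_j}=0 .$$
Write $\lambda_j=\ell_{r_j}$, and let $D_j=D_x$ for some $x$ with $|x|=r_j$. By Lemma 3.2 there is $c_0>0$ such that $|D_jy|\ge3c_0$ whenever $|y|\ge r_j$. For integers $s\ge0$, define
$$a_s=\min\{\lambda_s(x,y):d(x,y)\ge c_0\}.$$

**Lemma 3.4.** *For $R,\varepsilon>0$ there is $C$ with the following property. For all $s\ge0$ and $x,y\in B(e,R)$, there are $x'\in B(x,\varepsilon)$ and $y'\in B(y,\varepsilon)$ with $\lambda_s(x',y')\le Ca_s$.*

*Proof.* By using a finite $\varepsilon/2$-net, it suffices to prove the assertion for each fixed pair $x\neq y$ and each $\varepsilon$. Suppose that it fails. Then there are $s_i\to\infty$ such that
$$\frac{1}{a_{s_i}}\min\big\{\lambda_{s_i}(x',y'):x'\in B(x,\varepsilon),\ y'\in B(y,\varepsilon)\big\}\longrightarrow\infty.\tag{4}$$
Take chains $\Gamma_i$ realizing $a_{s_i}$ and starting at $e$. By minimality they lie in $B(e,c_0+r_0)$. After passing to a subsequence, they converge in the Hausdorff metric to a compact set $K$ of diameter at least $c_0$.

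We claim that there are $u,v\in K$ and $h\in\mathrm{QM}$, with pole outside $K$, such that $d(hu,x)<\varepsilon$ and $d(hv,y)<\varepsilon$.

Suppose first that $K$ has empty interior. By 2-transitivity, some $h_0\in\mathrm{QM}$ sends two points $u,v\in K$ to $x,y$. If its pole $w_0$ is outside $K$, we are done. Otherwise, since orbit maps are open, there are $g\in H$ arbitrarily close to the identity with $gw_0\notin K$. Take $h=h_0g^{-1}$.

If $K$ has an interior point, choose $g\in H$ and $c>0$ with $gK\supset B(e,c)$. For $|z'|\ge c$, Lemma 3.2 gives $|D_zz'|\gtrsim1/\eta(|z|/c)$, where $\eta$ is the common distortion function. So $D_zgK$ contains $x$ and $y$ when $z$ is close enough to $e$. Take $h=D_zg$. This proves the claim.

Choose $u_i,v_i\in\Gamma_i$ converging to $u,v$, and a compact neighbourhood $E$ of $K$ missing the pole of $h$. There is a compact identity neighbourhood $U\subset H$ such that, for all large $i$ and all $g\in U$,
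$$g\Gamma_i\subset E,\qquad hgu_i\in B(x,\varepsilon),\qquad hgv_i\in B(y,\varepsilon).$$
Apply Lemma 3.3 to the part of $\Gamma_i$ between $u_i$ and $v_i$, with $r=t=r_{s_i}\to0$. Since $h,E,U$ are fixed, we obtain $g_i\in U$ with $\lambda_{s_i}(hg_iu_i,hg_iv_i)\le Ca_{s_i}$, where $C$ is independent of $i$. This contradicts (4). ∎

**Lemma 3.5.** *For $A\ge1$ and $\varepsilon>0$ there is $C$ with the following property. Let $j\in\mathbb Z$ and $s\ge0$, and let $(h,i,i')$ be either $(D_j,j,0)$ or $(D_j^{-1},0,j)$. Suppose that $x,y$ are joined by an $r_{i+s}$-chain with $n$ steps in $B(e,Ar_i)$. Then there are $x',y'$ within $\varepsilon r_{i'}$ of $hx,hy$ respectively, with $\lambda_{i'+s}(x',y')\le Cn$.*

*Proof.* Put
$$U=\{g\in H:\ d(gx,x)\le\delta r_i,\ d(gy,y)\le\delta r_i\}.$$
By (Z), we can choose $\delta=\delta(A,\varepsilon)\in(0,1]$ so that $hgx$ and $hgy$ are within $\varepsilon r_{i'}$ of $hx$ and $hy$ for all $g\in U$.

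We bound $\nu(U)$ from below. Partition $B(e,(A+1)r_i)$ into at most $k=k(A,\delta)$ Borel sets of diameter at most $\delta r_i$. Classify the elements $g$ with $|ge|\le r_i$ by the two sets containing $gx$ and $gy$. Some class $U_1$ has measure at least $V(r_i)/k^2$. For $g_1\in U_1$ we have $g_1^{-1}U_1\subset U$. Thus $\nu(U)\gtrsim2^{-i}$.

Apply Lemma 3.3 with $E=B(e,(3A+1)r_i)$, $r=r_{i+s}$ and $t=r_{i'+s}$. By (Z) and (1), $m(hE^r)\lesssim2^{-i'}$. Hence
$$\frac{V(r)\,m(hE^r)}{V(t)\,\nu(U)}\lesssim\frac{2^{-i-s}\,2^{-i'}}{2^{-i'-s}\,2^{-i}}=1,$$
which gives the required bound. ∎

For $k\ge j$ and $s\geq 0$, define
$$n(j,k)=\min\{\lambda_k(x,y):d(x,y)\ge r_j\},$$
$$b_s=\sup\{\lambda_{j+s}(x,y):j\in\mathbb Z,\ d(x,y)\le r_j\}.$$
By (3), $b_s$ is finite. Since the distance $r_j$ is attained, $n(j,j+s)\le b_s$.

**Lemma 3.6.** *There is $\alpha>0$ such that $n(j,j+s)\asymp b_s\asymp2^{\alpha s}$, uniformly in $j\in\mathbb Z$ and $s\ge0$.*

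*Proof.* **Lower bound.** A chain realizing $n(j,j+s)$ and starting at $e$ lies in $B(e,2r_j)$. Apply Lemma 3.5 to it with $h=D_j$ and $\varepsilon=c_0/r_0$. The resulting points are at least $c_0$ apart, so
$$a_s\lesssim n(j,j+s).\tag{5}$$

Let $s\geq k\ge0$. A chain realizing $a_s$ contains at least $\lfloor c_0/(2r_k)\rfloor$ consecutive subchains whose endpoints are at distance between $r_k$ and $2r_k$. By (5),
$$a_s\ge\lfloor c_0/(2r_k)\rfloor\, n(k,s)\gtrsim\lfloor c_0/(2r_k)\rfloor\, a_{s-k}.$$
We can therefore fix $k\ge1$ such that
$$a_{s-k}\le a_s/4\qquad\text{for all }s\ge k.\tag{6}$$

**Upper bound.** Let $|y|\le r_j$ and $s\ge k$. By (Z), $D_jy$ lies in a fixed ball $B(e,R)$. Also by (Z), there is $\varepsilon_1\in(0,1]$, independent of $j$, such that $D_j^{-1}$ sends $\varepsilon_1$-close points of $B(e,R+1)$ to points at distance at most $4^{-k}r_j/2$.

Lemma 3.4 gives an $r_s$-chain with at most $Ca_s$ steps whose endpoints are within $\varepsilon_1$ of $e$ and $D_jy$. By the definition of $a_s$, any run of at most $a_s$ steps moves a distance at most $c_0+r_0$. So this chain lies in a ball about $e$ whose radius is independent of $j,s,y$.

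Apply Lemma 3.5 to this chain with $h=D_j^{-1}$ and $\varepsilon=4^{-k}/2$. We obtain points $x',y'$ within $4^{-k}r_j\le r_{j+k}$ of $e,y$, with $\lambda_{j+s}(x',y')\le C'a_s$. Each of the two remaining gaps can be crossed in at most $b_{s-k}$ steps. By homogeneity,
$$b_s\le C'a_s+2b_{s-k}.$$
Dividing by $a_s$ and using (6) gives
$$\frac{b_s}{a_s}\le C'+\frac12\,\frac{b_{s-k}}{a_{s-k}}.$$
Hence $b_s\lesssim a_s$. Together with (5), this shows that $a_s\asymp n(j,j+s)\asymp b_s$.

**Multiplicativity.** Refining each step of a chain gives $b_{s+t}\le b_sb_t$.

Conversely, cut a chain realizing $n(0,s+t)$ into blocks of $n(s,s+t)$ steps, the last possibly shorter. All but the last step of a block together move a distance less than $r_s$. So each block can be replaced by two $r_s$-steps. Since $n(0,s+t)\ge n(s,s+t)$, we get
$$n(0,s)\le2\left\lceil\frac{n(0,s+t)}{n(s,s+t)}\right\rceil\le\frac{4\,n(0,s+t)}{n(s,s+t)}.$$
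Thus $b_sb_t\le C''b_{s+t}$. Fekete's lemma, applied to the submultiplicative sequence $b_s$ and the supermultiplicative sequence $b_s/C''$, gives $2^{\alpha s}\le b_s\le C''2^{\alpha s}$ for some $\alpha$. By (6), $\alpha>0$. ∎

### 3.4. Conclusion of the proof

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$ and put
$$\rho(x,y)=\lim_{k\to\omega}2^{-\alpha k}\lambda_k(x,y).$$
If $r_{j+1}\le d(x,y)\le r_j$ and $k>j$, then $n(j+1,k)\le\lambda_k(x,y)\le b_{k-j}$. So Lemma 3.6 gives
$$\rho(x,y)\asymp V(d(x,y))^\alpha .$$
Thus $\rho$ is a proper $H$-invariant metric. By (1), the identity $(M,d)\to(M,\rho)$ is quasisymmetric.

The metric $\rho$ has midpoints. Indeed, let $z_k$ be a middle point of a shortest $r_k$-chain from $x$ to $y$. The lower bound in Lemma 3.6 shows that $(z_k)$ is bounded. Let $z$ be its $\omega$-limit. The upper bound gives $\lim_\omega2^{-\alpha k}\lambda_k(z,z_k)=0$, so $\rho(x,z)=\rho(z,y)=\rho(x,y)/2$. Being proper, $(M,\rho)$ is therefore geodesic. It has finite topological dimension because $(M,d)$ is doubling.

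We finish as in [LD]. By (N1), the spaces $(M,2^{\alpha j}\rho,e)$ converge to a Carnot group $N$ as $j\to\infty$. The maps
$$D_j^{-1}:(M,d)\to(M,2^{\alpha j}\rho)$$
are uniformly quasisymmetric and fix $e$. Each sends some point at distance $\asymp1$ from $e$ to a point at distance $\asymp1$ from $e$. Hence they subconverge to a quasisymmetric homeomorphism $M\to N$. This proves Theorem D. ∎

## 4. Uniform groups with conical points

This section adapts Tukia's argument [Tu]. Dymarz–Fisher–Xie [DFX, Theorem 1.1] carried it out on Carnot groups for actions that are cocompact on triples. Our actions need not be cocompact, so we give a proof.

**Proposition 4.1.** *Let $N$ be a nontrivial Carnot group. Suppose that a countable group $G$ acts on $\hat N$ by uniformly quasi-Möbius homeomorphisms, with no global fixed point, and that almost every point is conical. Then $N$ is Iwasawa.*

*Proof.* Since $\mathbb R$ and $\mathbb R^2$ are Iwasawa, assume $\dim N\ge3$. An $\eta$-quasi-Möbius map with pole $w$ is $\eta(2\,\cdot)$-quasisymmetric on each ball $B(x,d(x,w)/3)$. So (N2) applies to it on $N\setminus\{w\}$.

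**An invariant conformal structure.** Let $\mathcal C$ be the space of inner products on $V_1$ up to scale. It is a Hadamard manifold on which $GL(V_1)$ acts isometrically by pullback. Fix $\kappa_0\in\mathcal C$.

On a $G$-invariant set of full measure, the sets $\{Dg(x)^*\kappa_0:g\in G\}$ are defined and lie in a fixed bounded subset of $\mathcal C$. Let $\mu(x)$ be the circumcentre of this set. The function $\mu$ is bounded. It is measurable, being the limit of the circumcentres over finite subsets exhausting $G$. By the chain rule,
$$Dg(x)^*\mu(gx)=\mu(x).$$

Represent each element of $\mathcal C$ by the inner product whose Carnot–Carathéodory unit ball has Haar measure $1$. This representative depends continuously on the class. If a graded automorphism $A$ satisfies $A^*\kappa'=\Lambda^2\kappa$ for two such representatives, it maps the unit $\kappa$-ball onto the $\kappa'$-ball of radius $\Lambda$. So $|\det A|=\Lambda^Q$, and
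$$|\xi\circ A|_\kappa^Q=|\det A|\,|\xi|^Q_{\kappa'}\qquad(\xi\in V_1^*).\tag{7}$$

**Zooming in.** By Lebesgue differentiation, some conical point in $N$ is a point of approximate continuity of $\mu$. After a translation, assume that it is the identity $e$, and put $\kappa=\mu(e)$.

Take $g_n,a,b$ as in the definition of a conical point, and choose $c\notin\{a,b\}$. Then $z_n=g_n^{-1}c\to e$, and $z_n\neq e$ for large $n$. Put $t_n=d(e,z_n)$. The maps $T_n=g_n\delta_{t_n}$ send the uniformly separated triples $(e,\delta_{1/t_n}z_n,\infty)$ to triples converging to $(a,c,b)$. After passing to a subsequence, $T_n^{\pm1}\to T^{\pm1}$ uniformly, with $T$ quasi-Möbius.

Fix $g\in G$, and put $h_n=T_n^{-1}gT_n$ and $h=T^{-1}gT$. Then $h_n^{\pm1}\to h^{\pm1}$ uniformly on $\hat N$. The map $h_n$ preserves the structure $\mu_n=\mu\circ\delta_{t_n}$. The functions $\mu_n$ are uniformly bounded and converge to $\kappa$ in measure on bounded sets.

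**The limit is conformal.** Let $\Omega=N\setminus\{h^{-1}\infty\}$. Fix $\xi\in V_1^*$ and a nonnegative $\varphi\in C_c(h\Omega)$. Choose a relatively compact open set $W\subset\Omega$ containing the support of $\varphi\circ h$. For large $n$, it contains the support of $\varphi\circ h_n$, and the sets $h_nW$ are uniformly bounded in $N$.

By (7),
$$\int_W|\xi\circ Dh_n|_\kappa^Q\lesssim\int_WJ_{h_n},$$
and the right side is bounded. Since $\xi\pi h_n\to\xi\pi h$ uniformly on $W$, it follows that $\xi\circ Dh_n\rightharpoonup\xi\circ Dh$ weakly in $L^Q(W)$.

Write $|\cdot|_{\mu_n(x)}=|S_n(x)\,\cdot\,|_\kappa$ on $V_1^*$, with $S_n(x)$ positive and self-adjoint. The operators $(\varphi\circ h_n)^{1/Q}S_n$ are uniformly bounded and converge in measure on $W$ to $(\varphi\circ h)^{1/Q}I$. Multiplying by them therefore preserves weak convergence. Lower semicontinuity of the norm, (7), and change of variables give
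$$\begin{aligned}
\int(\varphi\circ h)\,|\xi\circ Dh|_\kappa^Q
&\le\liminf_n\int(\varphi\circ h_n)\,|\xi\circ Dh_n|_{\mu_n}^Q
=\liminf_n\int\varphi\,|\xi|_{\mu_n}^Q\\
&=|\xi|_\kappa^Q\int\varphi
=|\xi|_\kappa^Q\int(\varphi\circ h)\,J_h .
\end{aligned}$$
Let $\varphi$ vary, and let $\xi$ range over a countable dense set. We find that for almost every $x$, the $\kappa$-operator norm $\Lambda$ of $Dh(x)|_{V_1}$ satisfies $\Lambda^Q\le J_h(x)$.

For the metric defined by $\kappa$, the automorphism $Dh(x)$ maps $B(e,1)$ onto a closed subset of $B(e,\Lambda)$. This subset has measure $J_h(x)\ge\Lambda^Q$, so it is all of $B(e,\Lambda)$. Hence $Dh(x)|_{V_1}$ is a similarity.

If $N$ were not Iwasawa, (N3) would show that $h$ is affine on $\Omega$, and so $h(\infty)=\infty$ by continuity. Then every $g\in G$ would fix $T(\infty)$, contrary to hypothesis. ∎

## 5. The limit inside a cusp

**Proposition 5.1.** *Let $X,X'$ be models of $(G,\mathcal P),(G',\mathcal P')$. Suppose that there are quasi-isometries $f_n:X\to X'$ with uniform constants, and elements $g_n\in G$, such that $d(f_n(g_no),G'o')\to\infty$. Then $X$ is quasi-isometric to a symmetric space.*

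*Proof.* Precompose $f_n$ with $g_n$, postcompose with a suitable element of $G'$, and pass to a subsequence. By (X2), we may assume that $f_n(o)$ is at bounded distance from $y_n=\gamma(t_n)$, where $t_n\to\infty$ and $\gamma$ is a fixed ray from $o'$ to a parabolic point $p$. Let $P<G'$ be the stabilizer of $p$. Put $Z=\partial X$, $Z'=\partial X'$ and $\phi_n=\partial f_n$.

**An invariant metric on $Z'\setminus\{p\}$.** Fix a small $\epsilon>0$ and visual metrics $\theta_y\asymp \exp(-\epsilon(\cdot|\cdot)_y)$ on $Z'$, with constants independent of $y\in X'$. Define
$$I_y(a,b)=\frac{\theta_y(a,b)}{\theta_y(a,p)\,\theta_y(b,p)}.$$
Let $\beta(y)=\lim_{t\to\infty}(d(y,\gamma(t))-t)$ be the Busemann function. Expanding the three Gromov products gives
$$I_y\asymp \exp(\epsilon\beta(y))\,I_{o'}.$$
Since $\beta$ is bounded on $Po'$, we have $I_{o'}(ga,gb)\asymp I_{o'}(a,b)$ uniformly for $g\in P$.

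The function $I_{o'}$ is comparable to a metric [BHX]. The supremum of the $P$-translates of this metric is a $P$-invariant metric $d'$ on $Z'\setminus\{p\}$, and
$$\exp(-\epsilon t_n)\,d'\asymp I_{y_n}.\tag{8}$$
By cocompactness, there is $C_0$ such that every $P$-orbit is $C_0$-dense for $d'$. Since $P$ is finitely generated, we may enlarge $C_0$ so that any two points of $Z'\setminus\{p\}$ are joined by a $C_0$-chain.

**Passing to the limit.** Put $\theta_n(a,b)=\theta_{y_n}(\phi_na,\phi_nb)$. By (X3), these metrics on $Z$ are uniformly bi-Hölder and uniformly quasi-Möbius equivalent to a fixed visual metric. By Arzelà–Ascoli, we may assume that they converge uniformly to a metric $\theta$ with the same two properties. We may also assume that $w_n=\phi_n^{-1}p$ converges to a point $w$.

On $Z\setminus\{w_n\}$, put $d_n(a,b)=\exp(-\epsilon t_n)\,d'(\phi_na,\phi_nb)$. By (8),
$$d_n(a,b)\asymp\frac{\theta_n(a,b)}{\theta_n(a,w_n)\,\theta_n(b,w_n)}.\tag{9}$$
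A further subsequence converges locally uniformly on $M=Z\setminus\{w\}$ to a metric $d$ with
$$d(a,b)\asymp\frac{\theta(a,b)}{\theta(a,w)\,\theta(b,w)}.$$
Since $Z$ is compact and perfect, $(M,d)$ is proper and unbounded. Identifying $w$ with $\infty$ gives a quasi-Möbius homeomorphism $Z\to\hat M$. By (9), the $d_n$-balls with a fixed centre in $M$ and a fixed radius eventually lie in a fixed compact subset of $M$.

**The hypotheses of Theorem D.** Given $a,b\in M$, choose $k_n\in\phi_n^{-1}P\phi_n$ with $d_n(k_na,b)\le C_0\exp(-\epsilon t_n)$. The maps $k_n^{\pm1}$ are $d_n$-isometries. By Arzelà–Ascoli, they subconverge to mutually inverse isometries of $(M,d)$, the first of which takes $a$ to $b$. So $\operatorname{Isom}(M)$ is transitive.

Next, fix $a\in M$. For large $n$ there is a chain starting at $a$, with $d_n$-steps at most $C_0\exp(-\epsilon t_n)$, that stops when it first reaches $d_n$-distance at least $1$ from $a$. These chains lie in a fixed compact subset of $M$, and their step sizes tend to zero. A subsequential Hausdorff limit is a continuum of diameter at least $1$.

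Finally, $G$ acts on $\hat M$ by uniformly quasi-Möbius maps and does not fix $\infty$, by (X1).

Theorem D now gives a quasi-Möbius homeomorphism $\partial X\to\hat N$, for a nontrivial Carnot group $N$. By (X1), the transported action of $G$ satisfies the hypotheses of Proposition 4.1. So $N$ is Iwasawa, and $\partial X$ is quasisymmetric to the boundary of a symmetric space. By (X3), $X$ is quasi-isometric to that space. ∎

## 6. Proofs of the main results

**Proof of Theorem A.** Let $\bar f$ be a quasi-inverse of $f$. Neither $X$ nor $X'$ is quasi-isometric to a symmetric space. Applying Proposition 5.1 in both directions gives $D$ such that $f(Go)$ lies in the $D$-neighbourhood of $G'o'$, and $\bar f(G'o')$ lies in the $D$-neighbourhood of $Go$. Since the proposition allows a sequence of maps, $D$ depends only on the pointed models and the constants of $f$.

Choose $q(g)\in G'$ with $d(f(go),q(g)o')\le D$, and define $\bar q$ from $\bar f$ in the same way. The actions are proper and isometric, so a bound on the distance between two orbit points gives a bound on the word distance between the group elements, and conversely. Thus $q$ and $\bar q$ take adjacent elements to elements at bounded distance, and their compositions are at bounded distance from the identity maps. Hence $q$ is a quasi-isometry with quasi-inverse $\bar q$.

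For each $P\in\mathcal P$, fix a ray $\gamma_P$ from $o$ to its parabolic point $p_P$. The assignment $gP\mapsto gp_P$ is a bijection from peripheral cosets to parabolic points. Write $A_p$ for the coset corresponding to $p$, and similarly $A'_{p'}$ for $G'$.

Let $g\in A_p$, where $A_p$ is a coset of $P$. The ray $g\gamma_P$ runs from $go$ to $p$. By (X2), $d(g\gamma_P(t),Go)\to\infty$ uniformly in $g$. Since $\bar f(G'o')$ is close to $Go$, it follows that $d(f(g\gamma_P(t)),G'o')\to\infty$ uniformly as well.

So there is a uniform $t_0$ such that the piecewise geodesic path through the points $f(g\gamma_P(t_0+k))$, $k=0,1,2,\dots$, avoids $X_0'$. This path is connected, so it lies in a single horoball $B_{p'}$. It converges to $\partial f(p)$, and therefore $\partial f(p)=p'$ is parabolic.

The point $q(g)o'$ is uniformly close to $B_{p'}$ and lies outside it. It is therefore uniformly close to the frontier of $B_{p'}$. By (X2), $q(g)$ is uniformly close to $A'_{p'}$. Thus $q(A_p)$ lies in a uniform neighbourhood of $A'_{\partial f(p)}$.

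The same argument applies to $\bar f$. So $\partial f$ is a bijection between the sets of parabolic points, and $q(A_p)$ and $A'_{\partial f(p)}$ are at uniformly bounded Hausdorff distance. ∎

**Proof of Theorem B.** Quasi-isometries of cusped spaces correspond to quasisymmetries of their boundaries by (X3).

(1) The "if" direction is [HH, Theorems 1.2 and 1.3]. Conversely, suppose that the cusped spaces are quasi-isometric. If they are quasi-isometric to a symmetric space $S$, both pairs are lattice pairs for $S$ by [HH, Theorem 1.3]. Otherwise Theorem A applies.

(2) The limit set of $G$ is the whole boundary. So by (X3), a quasi-isometry of $X(G,\mathcal P)$ is determined up to bounded distance by its restriction to $G$. Extension is therefore a well-defined homomorphism, and it is injective because the action is proper.

It is surjective by Theorem A if the pair is not a lattice pair, and trivially if $\mathcal P=\emptyset$. For a non-uniform lattice pair, $\mathrm{QS}(\partial(G,\mathcal P))$ is transitive on the boundary sphere. The image of $\mathrm{QI}(G,\mathcal P)$ preserves the nonempty countable set of parabolic points, so it is a proper subgroup.

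(3) The "only if" direction is Groff's theorem, and the "if" direction is Theorem A. By [BDM], $\mathrm{QI}(G)=\mathrm{QI}(G,\mathcal P)$, so the last assertion follows from (2). ∎

**Proof of Corollary C.** In (1), the finitely generated group is non-elementary hyperbolic, and its Cayley graph is a model with no parabolic points. The conclusion of Theorem A cannot hold, so the model is quasi-isometric to a symmetric space.

In (2), the universal covers are models [Bo1], and Theorem A applies directly.

In (3), the convex hulls of the limit sets are models. Their boundaries are not spheres, so they are not quasi-isometric to symmetric spaces. Extend the quasisymmetry by (X3) and apply Theorem A. ∎
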